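# On the parity conjecture and the order of the Tate–Shafarevich group modulo squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming that Tate–Shafarevich groups are finite, we prove a product formula for every polarised abelian variety over a number field. Its sign is the parity conjecture. Its valuation at an odd prime $p$ gives the parity of the exponent of $p$ in the order of the Tate–Shafarevich group. There is no restriction on the dimension, the polarisation, the reduction type or the odd prime.

## 1. Introduction

### 1.1. Main results

The Birch–Swinnerton-Dyer conjecture for an abelian variety $A$ over a number field $K$ involves two invariants that are hard to compute: the rank and the order of $Ш_{A/K}$. This article shows that local signs determine the first modulo 2, and the odd part of the second modulo squares.

For the rank, the expected signs are the local root numbers.

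**Conjecture 1.1** (Parity conjecture). $(-1)^{\operatorname{rk}A/K}=\prod_v w(A/K_v)$.

The order of $Ш$, if finite, is a square or twice a square when $A$ is principally polarised [PS]. For other polarisations, odd primes can occur to an odd power [St, Ke, Ko].

We assume throughout:

**Hypothesis (Ш).** The Tate–Shafarevich group of every abelian variety over a number field is finite.

To a polarised abelian variety $(A,\lambda)$ over a local field $k$ we attach a sign $w_p(A/k,\lambda)$ for each odd prime $p$ (Definition 1.5). It is $1$ if $p\nmid\deg\lambda$. Put
$$W(A/k,\lambda)=w(A/k)\prod_{p\,:\,w_p(A/k,\lambda)=-1}p .$$
For an isogeny $\phi$ over a field $K$, let $z_K(\phi)=|\operatorname{coker}\phi|/|\ker\phi|$, computed on $K$-points.

**Theorem 1.2** (= Theorem 8.4). *Assume (Ш). For every abelian variety $A$ over a number field $K$ and every polarisation $\lambda$,*
$$(-1)^{\operatorname{rk}A/K}\cdot|Ш_{A/K}|\cdot z_K(\lambda)=\prod_vW(A/K_v,\lambda)$$
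*up to rational squares and powers of 2.*

Comparing signs gives Conjecture 1.1. Under finiteness hypotheses, that conjecture was proved for elliptic curves in [DD]. Dokchitser and Maistret [DM] proved it for semistable principally polarised abelian surfaces, with a condition at 2 that Gehrunger [Ge] has since removed. For Jacobians of higher genus see [DGKM].

The main new content of Theorem 1.2 lies in its valuations. Poonen and Stoll [PS] determined $|Ш|$ modulo squares for Jacobians, and the examples of [St, Ke, Ko] rely on isogenies to products or Weil restrictions. Theorem 1.2 needs no such structure. It covers small primes, ramified primes and primes of arbitrarily bad reduction.

The theorem has two limitations. It does not determine the exponent of 2 in $|Ш|$. Also, unlike [DM], it uses finiteness of $Ш$ for auxiliary abelian varieties. According to [Ge, §1], (Ш) has recently been proved by OpenAI. We have not examined that proof, and keep (Ш) as a hypothesis.

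### 1.2. Parity of Selmer groups of symplectic modules

Let $p$ be odd. A Galois module $M$ over $\bar{\mathbb F}_p$ is *symplectic* if it has a perfect alternating pairing with values in $\bar{\mathbb F}_p(1)$. It is *metabolic* if it has a Galois-stable Lagrangian. Over a local field $k$, cup product makes $H^1(k,M)$ a quadratic space.

**Definition 1.3.** Let $L\subset H^1(k,M)$ be Lagrangian. If $M$ has a stable Lagrangian $C$, let $L_C$ be the preimage of $L$ in $H^1(k,C)$ and set
$$w(M,L)=(\det C)(-1)\cdot(-1)^{\dim L_C-\dim H^0(k,C)}. \tag{1}$$
In general, choose a standard $p$-adic representation $V$ (a sum of inductions of dihedral ones, see §4.1) such that $M\oplus\bar V$ is metabolic. Let $L_V$ be its Bloch–Kato condition and set
$$w(M,L)=w(V)\,w(M\oplus\bar V,L\oplus L_V). \tag{2}$$
Neither sign depends on the choices (Lemmas 3.1 and 8.1).

**Theorem 1.4** (= Theorem 8.2). *Assume (Ш). Let $M$ be a symplectic module over a number field $K$, with Lagrangian local conditions $L_v$, almost all unramified. Then*
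$$(-1)^{\dim\operatorname{Sel}(M,L)-\dim H^0(K,M)}=\prod_vw(M,L_v).$$

Formula (1) is modelled on the isogeny formula of [CFKS]. Comparing Lagrangians with root numbers goes back to Mazur–Rubin [MR] and Nekovář [Ne3]; see [BKNO] for rank two over $\mathbb Q_p$. An analogue for 3-manifolds appears in [SW].

**Definition 1.5.** Let $Y$ be the $p$-primary part of $\ker\lambda$. The subgroup $I=\sum_i(p^iY\cap Y[p^i])$ is isotropic. Hence $\lambda=\phi^t\lambda'\phi$, where $\phi:A\to A'=A/I$ and $\lambda'$ is a polarisation of $A'$. The $p$-part $N=I^\perp/I$ of $\ker\lambda'$ is killed by $p$. With $L\subset H^1(k,N)$ the Kummer image, set
$$w_p(A/k,\lambda)=w(N,L)\cdot(-1)^{\operatorname{ord}_pz_k(\phi)}.$$

**Example 1.6.** Suppose that $p^2\,\|\,\deg\lambda$, and that $A$ has good reduction everywhere and is ordinary above $p$. At $v\mid p$, take $C$ to be the connected part of $N$. Both factors in (1) are then $(-1)^{[K_v:\mathbb Q_p]}$. So $w_p=1$ at finite places and $w_p=-1$ at infinite ones. If $K$ has an odd number of infinite places, and $A(K)$ and $A^t(K)$ are finite of order prime to $p$, then $p$ divides $|Ш_{A/K}|$ to an odd power.

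### 1.3. Overview

The heart of the proof is Theorem 1.4 for modules that are metabolic at every place. After preliminaries in §§2–3, we show in §4 that every two-dimensional module comes from a Hilbert–Blumenthal abelian variety over an extension of *odd* degree. Such twisted moduli spaces were used by Taylor [Ta2].

There are then two main steps. In §5 we reduce to Galois groups that are 2-groups, in the spirit of [DM, Appendix B]. In §6 we use Oliver's logarithm to show that Selmer parity is local for 2-adic representations with pro-2 image.

In §7 we combine these steps to replace a module by one with the same local behaviour, built from CM forms over totally real fields. There a theorem of Nekovář applies. The general statements follow in §8. Hypothesis (Ш) is what lets us pass between different primes.

## 2. Notation and background

### 2.1. General notation

Local fields $k$ have characteristic 0, and $p$ is a fixed odd prime. Fix $\bar{\mathbb Q}\subset\mathbb C$ and embeddings $\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$.

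A *module* has coefficients in $\bar{\mathbb F}_\ell$ with $\ell$ odd, and a *representation* has coefficients in $\bar{\mathbb Q}_\ell$. Unless stated otherwise, $\ell=p$. Both are continuous, finite-dimensional and finitely ramified. We write:

- $X^*=X^\vee(1)$ and $h^i=\dim H^i$;
- $\chi$ for the cyclotomic character and $\omega$ for its reduction mod $p$;
- $\chi^{1/2}$ for an unramified square root of $\chi$, over a non-archimedean field that is not $\ell$-adic.

Characters are evaluated on $k^\times$ by class field theory.

The terms symplectic and metabolic also apply to representations. *Hyperbolic* means of the form $X\oplus X^*$. *Orthogonal* means having an invariant perfect symmetric form.

A symplectic object is metabolic if and only if each irreducible symplectic constituent has even multiplicity. A semisimple metabolic object is hyperbolic. Symplectic modules modulo metabolic ones form an $\mathbb F_2$-vector space $\mathcal W^-(K)$. It is a module over the corresponding ring $\mathcal W^+(K)$ of orthogonal modules.

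Let $\nu:G_{\mathbb Q}\to\mathbb F_p^\times$ be the character of odd order such that $\omega/\nu^2$ has 2-power order. A symplectic module $M$ is *2-primary* if $M\otimes\nu^{-1}$ has a 2-group as its image. Equivalently, its projective image is a 2-group.

Over a non-archimedean field that is not $p$-adic, a 2-primary $M$ has a *canonical lift*. Indeed, $M\otimes\chi^{-1/2}$ is a module for a 2-group; lift it to characteristic 0 and twist back.

### 2.2. Selmer groups

Put $\sigma(M,L)=(-1)^{\dim\operatorname{Sel}(M,L)-h^0(K,M)}$. By [MR, Thm. 1.4],
$$\sigma(M,L)\,\sigma(M,L')=\prod_v(-1)^{\dim L_v/(L_v\cap L'_v)}. \tag{3}$$

### 2.3. Abelian representations

An *abelian representation* $V$ over $K$ is given by an abelian variety $B/K$ and an idempotent $e\in\operatorname{End}_K(B)\otimes\bar{\mathbb Q}$, such that the realisations $e(V_\ell B\otimes\bar{\mathbb Q}_\ell)$ are symplectic. This class is closed under sums, restriction, induction and tensoring with orthogonal Artin representations. The local Weil–Deligne representations and root numbers do not depend on $\ell$. Put
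$$r(V)=\dim e(B(K)\otimes\bar{\mathbb Q}),\qquad\delta(V)=(-1)^{r(V)}\prod_vw(V/K_v).$$

At finite places $H^0(K_v,V)=0$, and $H^1_f(K_v,V)$ is Lagrangian [BK]. By (Ш), $r(V)$ is the dimension of the Bloch–Kato Selmer group of every realisation.

After enlarging the coefficient field, $V$ has a self-dual lattice $T$. For odd $\ell$, let $\bar V$ be its reduction. Let $L_V\subset H^1(K_v,\bar V)$ be the image of those classes in $H^1(K_v,T)$ that map to $H^1_f$. Flach's pairing [Fl] is alternating, which gives
$$(-1)^{r(V)}=\sigma(\bar V,L_V). \tag{4}$$

### 2.4. Results from the literature

**Theorem 2.1** (Nekovář, [Ne1, §12.2], [Ne2, Thms. 1.4, 3.5]). *Let $g$ be a Hilbert newform of parallel weight 2 and trivial character. Suppose that the base field has odd degree or that $g$ has a supercuspidal component. Then, for at least one coefficient prime, the parity of the Selmer rank of $g$ is given by its root number.*

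Under (Ш) this says that $\delta=1$ for the associated abelian representation.

We use three facts about a finite group $G$.

**(G1)** In odd characteristic, the Brauer lift of a module with an invariant symmetric (resp. alternating) form is a difference of orthogonal (resp. symplectic) representations [Qu, Appendix].

**(G2)** A representation with an invariant alternating form is an integral combination of terms $X\oplus X^\vee$ and inductions of two-dimensional monomial representations of determinant 1 (Serre; see [Ma]).

**(G3)** An odd multiple of $\mathbf 1$ is a sum of inductions of virtual real representations from subgroups $C\rtimes P$. Here $C$ is cyclic of odd order and $P$ is a 2-group acting through $\pm1$ [Se, §12.6].

## 3. Local signs: metabolic case

In this section the coefficient prime $\ell$ is arbitrary for representations and odd for modules. Formula (1) makes sense for both. Write $\dim M=2n$. For archimedean $k$, (1) equals $(-1)^n$, which is also the root number of an abelian representation of that dimension.

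**Lemma 3.1.** *The sign (1) has the following properties.*

1. *It is independent of $C$.*
2. *$w(M,L)\,w(M,L')=(-1)^{\dim L/(L\cap L')}$.*
3. *It is multiplicative in direct sums. It is $1$ if $k$ is non-archimedean and not $\ell$-adic, and $M$ and $L$ are unramified.*
4. *$w(M\oplus M,L\oplus L)=1$ for every symplectic $M$.*
5. *Induction multiplies it by $(\det\operatorname{Ind}\mathbf 1)(-1)^n$, just as for root numbers.*

*Proof.* The image $L^C$ of $H^1(k,C)$ in $H^1(k,M)$ is Lagrangian, and
$$\dim L_C-h^0(C)=\dim(L\cap L^C)+h^0(C^*)-h^0(M).$$
This gives part 2, because the parity of $\dim(L\cap L^C)$ detects which of the two families of Lagrangians contains $L$.

For part 1 we may take $k$ non-archimedean. Let $C'$ be another stable Lagrangian and put $I=C\cap C'$. Pulling $L$ back to $I^\perp$ and pushing it forward gives a Lagrangian $L_1\subset H^1(k,I^\perp/I)$. There is an exact sequence
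$$0\to H^0(I)\to H^0(C)\to H^0(C/I)\to L_I\to L_C\to(L_1)_{C/I}\to0,$$
and likewise for $C'$. So we may assume $I=0$, that is, $M=C\oplus C'$ with $C'=C^*$. Then $\dim L_C+\dim L_{C'}\equiv h^1(C)\pmod 2$. The ratio of the two signs is therefore $\chi(-1)^n(-1)^{h^0(C)-h^1(C)+h^2(C)}$, which is $1$ by the Euler characteristic formula.

Part 4 follows from the same formula, with $C=\{(x,\sqrt{-1}\,x)\}$. Part 3 is immediate. Part 5 follows from Shapiro's lemma and the formula for the determinant of an induction. ∎

The local representations considered in the rest of this section are symplectic summands of localisations of abelian representations. Call one *elementary* in either of these cases:

- $k$ is not $\ell$-adic and the representation is metabolic;
- $k$ is $\ell$-adic and it is a sum of a hyperbolic representation and Tate modules of Tate curves.

**Lemma 3.2.** *If $V$ is elementary, then $w(V,H^1_f)$ is the root number $w(V)$.*

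*Proof.* Let $V=X\oplus X^*$. Its root number is $(\det\mathrm{WD}(X))(-1)$. This settles the case where $k$ is not $\ell$-adic. If $k$ is $\ell$-adic, then $a=\dim H^1_f(k,X)$ is the sum of the labelled Hodge–Tate weights of $X$. Since $(\det X)(-1)=(-1)^a(\det\mathrm{WD}(X))(-1)$, the claim follows.

For a Tate curve, take $C=\bar{\mathbb Q}_\ell(1)$. Then $L_C=H^1(k,C)$ and both signs are $-1$.

Finally, away from $\ell$ a metabolic $V$ is the sum of a hyperbolic representation and $Y\otimes\mathrm{sp}(2)$, with $Y$ an orthogonal Artin representation. For the latter take $C=Y(1)$. Both signs are $(\det Y)(-1)(-1)^{h^0(Y)}$. ∎

**Lemma 3.3.** *If $\ell$ is odd and $V$ is metabolic, then $w(\bar V,L_V)=w(V,H^1_f)$ for every self-dual lattice $T$.*

*Proof.* Let $\mathcal O$ be the coefficient ring and $C\subset T$ a saturated stable Lagrangian. Represent $R\Gamma(k,C)\to R\Gamma(k,T)$ by an inclusion $Q\subset P$ of finite free complexes in degrees $0,1,2$, with $Q$ and $P/Q$ minimal.

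Cup product vanishes on pairs of $C$-valued cochains. So it is represented by a pairing $P\otimes P\to\mathcal O[-2]$ that kills $Q\otimes Q$. As 2 is invertible, we may symmetrise this pairing. By local duality $P/Q\to Q^\vee[-2]$ is a quasi-isomorphism, and by minimality it is an isomorphism. Thus $P^1$ is a unimodular quadratic space with Lagrangian $Q^1$.

The cocycles whose class lies in $H^1_f$ form a second Lagrangian $Z\subset P^1$. On the generic and special fibres, $Z$ is the preimage of $L=H^1_f$ and of $L=L_V$, respectively. On either fibre,
$$\dim(Z\cap Q^1)=\dim L_C-h^0(C)+\operatorname{rank}Q^0 .$$
The parity of the intersection of two Lagrangians is constant on $\operatorname{Spec}\mathcal O$. ∎

When $\bar V$ is metabolic, define the *local defect*
$$D(V)=w(V)\,w(\bar V,L_V).$$
By Lemmas 3.2 and 3.3 it is $1$ for elementary $V$. Applying this to $V\oplus V$ with two different lattices shows that $D(V)$ does not depend on the lattice. It is multiplicative and invariant under induction.

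Now let $M$ be a module over a number field that is *locally metabolic*, meaning metabolic at every place. Put
$$\delta(M)=\sigma(M,L)\prod_vw(M,L_v).$$
This is independent of $L$, by (3) and Lemma 3.1. It is multiplicative and invariant under induction. By (4), an abelian representation with locally metabolic reduction satisfies
$$\delta(\bar V)=\delta(V)\prod_vD(V/K_v). \tag{5}$$

**Lemma 3.4.** *$\delta(M)$ depends only on the class of $M$ in $\mathcal W^-(K)$.*

*Proof.* It suffices to show that $\delta(M)=1$ when $M$ has a global Lagrangian $C$. Give $C$ and $C^*=M/C$ the induced local conditions, which are dual to each other. There is an exact sequence
$$0\to H^0(C)\to H^0(M)\to H^0(C^*)\to\operatorname{Sel}(C)\to\operatorname{Sel}(M)\to\operatorname{Sel}(C^*).$$
The image of the last map is the kernel of the Cassels–Tate pairing on $\operatorname{Sel}(C^*)$, which is antisymmetric [MS]. So that image has even codimension. The Greenberg–Wiles formula for $C$ now gives
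$$\sigma(M,L)=\prod_v(-1)^{\dim L_{v,C}-h^0(K_v,C)}.$$
Finally, $\prod_v(\det C)_v(-1)=1$ by reciprocity. ∎

## 4. Auxiliary abelian varieties

### 4.1. Dihedral representations

Let $k$ be non-archimedean. A $p$-adic representation of $G_k$ is *dihedral* if it has determinant $\chi$ and is induced from a character $\varphi$ of a quadratic extension. If $k$ is $p$-adic, we also require $\varphi$ to be de Rham with Hodge–Tate weights in $\{0,1\}$. A *standard* representation is a direct sum of inductions of dihedral ones.

**Lemma 4.1.** *For every symplectic module $M$ over $k$, there is a standard $V$ with $M\oplus\bar V$ metabolic. If $k$ is not $p$-adic, then for every symplectic representation $V'$ there is a standard $V$ with $V'\oplus V$ metabolic.*

*Proof.* We may assume that $M$ and $V'$ are irreducible. If $k$ is not $p$-adic, their twists by $\chi^{-1/2}$ have finite image, and (G1) and (G2) apply.

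If $k$ is $p$-adic, then $M$ is induced from a character $\theta$ of an unramified extension $l$. Self-duality gives $\theta^*=\theta^\tau$ with $\tau^2=1$. Since $M$ is not orthogonal up to twist by this duality, $\tau\ne1$. So $M$ is induced from the symplectic module $\operatorname{Ind}_{l/l^\tau}\theta$. Take a product of Lubin–Tate characters, one for each $\tau$-orbit of embeddings of $l$. Adjust it by a character of Hodge–Tate weight 0 so that its induction has determinant $\chi$. Then adjust by a Teichmüller character so that it reduces to $\theta$. ∎

Let $q>3$ be a prime with $q\equiv3\pmod 4$ and $q\neq p$. The field $\mathbb Q_q$ has a unique $Q_8$-extension. Let $V_q$ be its two-dimensional representation twisted by $\chi^{1/2}$. It is induced from $\mathbb Q_q(\sqrt q)$, and it is the Tate module of any elliptic curve of Kodaira type III.

**Proposition 4.2.** *Let $S\ni2,p$ be a finite set of primes not containing $q$. Let $K$ be a totally real field in which $q$ splits completely. At each place $v$ above $S$, prescribe either a dihedral representation $V_v$ or a character $\theta_v:G_{K_v}\to\bar{\mathbb F}_p^\times$. Then there is a two-dimensional abelian representation $U/K$ with $\delta(U)=1$ such that:*

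- *$U_v\cong V_v$ in the first case;*
- *$U_v$ is hyperbolic and $\bar U_v\cong\theta_v\oplus\theta_v^*$ in the second case;*
- *$U_v$ is hyperbolic at all other finite places, except for $j$ places above $q$, where it is $V_q$.*

*If $K=\mathbb Q$ and only characters are prescribed, then $j=1$. If all prescribed reductions are 2-primary, then $\bar U$ can be taken to be 2-primary.*

*Proof.* Choose a totally negative $d\in K$ with the following properties:

- at $v\mid S$, it defines the quadratic extension from which $V_v$ is induced, or is a square if $\theta_v$ is prescribed;
- it is $q$ times a square at $j$ places above $q$, and a square at the others;
- it is a unit at all remaining finite places except one, $\mathfrak r$.

Dirichlet's theorem for ray classes provides such a $d$. Since $(q,-1)_q=-1$, Hilbert reciprocity gives $(d,-1)_{\mathfrak r}=1$ for one parity of $j$. Take $j\in\{1,2\}$ of this parity, or $j\in\{0,1\}$ if $K=\mathbb Q$. If $K=\mathbb Q$ and $d$ is a square at $S$, the real place forces $j=1$.

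Put $L=K(\sqrt d)$, with quadratic character $\eta$. At non-split finite places outside $S$ and $q$ we have $\eta_v(-1)=1$, so $\eta_v=\alpha^2$ for some character $\alpha$. There we prescribe the restriction of $\alpha\chi^{1/2}$ to $L_v$, whose induction is hyperbolic. At the $j$ places above $q$ we prescribe a character inducing $V_q$.

Choose a CM type that gives the prescribed Hodge–Tate weights. Choose a Hecke character $\varphi_0$ of that type with $\det\operatorname{Ind}\varphi_0=\chi$. It remains to twist $\varphi_0$ by a finite order character of $\mathbb T(\mathbb A)/\mathbb T(K)$, where $\mathbb T$ is the norm-one torus. This character is prescribed, with some finite order $m$, on the product $J$ of the $\mathbb T(K_v)$ over $v\mid S$ and all non-split $v$.

By Grunwald–Wang in $L$, an element of $\mathbb T(K)$ that is a $4m$-th power at almost all split places is an $m$-th power in $\mathbb T(K)$. Hence $J\cap\mathbb T(K)\mathbb T(\mathbb A)^{4m}\subset J^m$, and the character exists. Let $\varphi$ be the twist and put $U=\operatorname{Ind}\varphi$. Theorem 2.1 applies, because either $K=\mathbb Q$ or $j\ge1$.

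For the last claim, divide $\varphi$ by the Teichmüller lift of the odd-order part of $\bar\varphi/\nu$. This is a character of $\mathbb T$ that is trivial at all the prescribed places. ∎

In particular, §3 applies to standard representations.

**Corollary 4.3.** *Let $V_v$ be standard representations over $\mathbb Q_v$, almost all zero. Then there is an abelian representation $U/\mathbb Q$ with $\delta(U)=1$ such that, for every prime $v$, $U_v$ is the sum of $V_v$ and an elementary representation.*

*Proof.* Apply Proposition 4.2 once for each dihedral representation involved, prescribing characters at the other places above $S$. Induce to $\mathbb Q$ and add. If $V_q$ occurs an odd number of times, add an elliptic curve over $\mathbb Q$ that has type III at $q$, is split multiplicative at $p$, and is semistable elsewhere. Such a curve exists by the Chinese remainder theorem, and it has $\delta=1$ by Theorem 2.1. ∎

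### 4.2. Hilbert–Blumenthal varieties over extensions of odd degree

Let $E\subset\bar{\mathbb Q}$ be totally real of degree $d$ and unramified at $p$. Let $\mathfrak p\mid p$ be the prime given by the fixed embedding, with residue field $\mathfrak f$.

Let $N$ be a two-dimensional symplectic $\mathfrak f[G_K]$-module. Let $X_N/K$ be the moduli space of polarised Hilbert–Blumenthal varieties $B$ for $\mathcal O_E$, with a fixed polarisation module and a symplectic isomorphism $B[\mathfrak p]\cong N$. It is a smooth, geometrically connected, fine moduli space [Ra, Ta2]. Each point gives a two-dimensional abelian representation $V(B)$ with reduction $N$.

For $N=\mathfrak f\oplus\mathfrak f(1)$ over $\mathbb Q$, fix a smooth projective toroidal compactification that is equivariant for $\operatorname{Sp}(N)$. Let $\mathbb E$ be the Hodge bundle, which has rank $d$. Choose an equivariant line bundle $\mathcal H$ such that $\mathcal E=\mathbb E\otimes\mathcal H^2$ is globally generated. Twisting gives a pair $(\bar X_N,\mathcal E_N)$ for every $N$.

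**Proposition 4.4.** *Let $E=\mathbb Q(\zeta_{2^m})^+$ with $m$ large. Then the zero scheme of a general section of $\mathcal E_N$ is a reduced finite subscheme of $X_N$ of odd degree. As $m$ grows, $\mathfrak f$ runs through all large extensions of $\mathbb F_p$ of 2-power degree.*

*Proof.* The degree $[\mathfrak f:\mathbb F_p]$ is the order of $p$ in $(\mathbb Z/2^m)^\times/\pm1$. This gives the last claim, and also $\operatorname{ord}_2(|\mathfrak f|^2-1)=m+1$.

By Bertini's theorem, it remains to show that $c_d(\mathcal E)$ has odd degree. Modulo 2 this degree equals that of $c_d(\mathbb E)$. Over $\mathbb C$ we have $\mathbb E=\bigoplus\mathbb E_i$ and $\Omega^1(\log)=\bigoplus\mathbb E_i^{2}$, with line bundles $\mathbb E_i$. The logarithmic Gauss–Bonnet theorem and Siegel's formula for the Euler characteristic give
$$\deg c_d(\mathbb E)=\pm|\mathrm{SL}_2(\mathfrak f)|\,\frac{\zeta_E(-1)}{2^d}=\pm|\mathrm{SL}_2(\mathfrak f)|\prod_\psi\frac{B_{2,\psi}}4,$$
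where $\psi$ runs over the characters of $\operatorname{Gal}(E/\mathbb Q)$.

The number $(1-25\psi(5))(1-2\psi(2))B_{2,\psi}/4$ is the integral of $\psi$ against a fixed $\mathbb Z_2$-valued Bernoulli measure on $1+4\mathbb Z_2$. It equals $1$ for trivial $\psi$, so it is a 2-adic unit for every $\psi$. The product over $\psi$ therefore has valuation $-\operatorname{ord}_2(1-25^d)=-(m+1)$. This cancels the valuation of $|\mathrm{SL}_2(\mathfrak f)|$. ∎

**Proposition 4.5.** *Let $N$ be any two-dimensional symplectic module over a number field $K$. Then there is a totally real field $F$ of odd degree such that, over $K\otimes F$, $N$ is the reduction of an abelian representation.*

*Proof.* Over an extension of odd degree, $N$ is 2-primary. By Proposition 4.4 it is some $B[\mathfrak p]$ over a further extension of odd degree. Choose $E'\supset E$ whose residue field is a field of definition for $N$. Then $B\otimes\mathcal O_{E'}$ is a point of odd degree on the space $X_N$ for $E'$. By Weil restriction, $\operatorname{Res}_{K/\mathbb Q}X_N$ has a closed point $P$ of odd degree.

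Choose a smooth geometrically connected curve $Y$ through $P$, with completion $\bar Y$ of genus $g$. We show that $Y$ has a totally real point of odd degree (compare [Sc]).

Let $P_{\mathbb R}\neq0$ be the sum of the real points of $P$. Let $I\subset Y(\mathbb R)$ be an arc disjoint from $P$. Sums of $g$ points of $I$ fill an open set in the Picard variety, whose real components are compact tori. So for large $s$, sums of $s$ points of $I$ fill a whole component. By perturbing the summands, we may take the $s$ points to be distinct.

For $n$ odd, $nP-P_{\mathbb R}$ is a norm from $\mathbb C$. It therefore lies in the component just described, for the appropriate $s$. Thus for large odd $n$, the system $|nP|$ has a reduced, totally real member supported on $Y$. These conditions are open, so there is such a member over $\mathbb Q$. One of its closed points has odd degree. ∎

## 5. Reduction to 2-groups

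**Lemma 5.1.** *Let $\Omega\subset\bar{\mathbb Q}$ have absolute Galois group $C\rtimes P$. Suppose that $C\ne1$ is procyclic of order prime to $2p$, and that $P$ is a pro-2 group acting through a non-trivial character $\eta:P\to\{\pm1\}$. Then there is a two-dimensional abelian representation $U$, over a number field in $\Omega$, such that $C$ acts non-trivially on $\bar U$.*

*Proof.* Let $K\subset\Omega$ be a number field to which a dihedral quotient of $G_\Omega$, of order twice an odd prime, descends. Let $L/K$ be the field cut out by $\eta$.

The kernel of the transfer $G_K^{ab}\to G_L^{ab}$ is generated by the complex conjugations that are non-trivial on $L$. The character $\omega\eta$ kills them. So there is a character $\theta$ of $G_L$ such that $N=\operatorname{Ind}\theta$ has determinant $\omega$. After multiplying $\theta$ by a character of the odd cyclic subgroup of the dihedral quotient if necessary, $C$ acts non-trivially on $N$.

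Suppose that $C$ fixes all totally real numbers. Take $F$ as in Proposition 4.5. Then $G_\Omega$ acts on the embeddings of $F$ through $P$. There is an odd number of them, so one is fixed. Thus $F\subset\Omega$ and we are done.

Otherwise, the dihedral quotient and $K$ can be chosen totally real. Then $N$ is irreducible and totally odd, and comes from a theta series of weight one. Hence it comes from a newform of parallel weight 2 (see [BDJ, §2]). The character of this form has $p$-power order, so a twist makes it trivial. If $[K:\mathbb Q]$ is even, level raising [Ta1] lets us assume that the form is special at some prime. It then occurs in the Jacobian of a Shimura curve. ∎

**Theorem 5.2.** *If $M$ is locally metabolic and becomes metabolic over an extension of odd degree, then $\delta(M)=1$.*

*Proof.* Call a finite extension $K'/K$ *good* if $\delta(M|_{K'}\otimes O)=1$ for all $O\in\mathcal W^+(K')$. Extensions of good fields are good, because $\delta$ is invariant under induction.

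Suppose that $K$ is not good. By Zorn's lemma, there is a maximal algebraic extension $\Omega/K$ containing no good field. Let $\mathcal T\subset\mathcal W^+(\Omega)$ be the ideal generated by inductions from proper finite extensions. Each such extension contains a good field. So a relation $1\in\mathcal T$ would descend to a number field inside $\Omega$ and show that it is good. Hence $1\notin\mathcal T$.

By (G3), $G_\Omega=C\rtimes P$, where $C$ is procyclic of odd order and $P$ is pro-2, acting through a character $\eta$. Moreover:

- $C\ne1$, since otherwise $M$ would be metabolic over $\Omega$;
- $\eta\neq1$, since otherwise the permutation module of a cyclic extension of odd degree would give $1\in\mathcal T$;
- $p\nmid|C|$, since otherwise the permutation module of degree $p$ would have class $1$ or $\eta$, and both are units.

Take $U$ from Lemma 5.1. Let $\ell$ be a prime dividing $|C|$. Let $\rho$ be a faithful two-dimensional representation of the dihedral quotient of order $2\ell$. Put
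$$x=\bar U\otimes\bar U(-1)\otimes(\bar\rho\oplus\mathbf 1\oplus\eta)\in\mathcal W^+(\Omega).$$

We claim that $\mathcal T$ and $x$ generate the unit ideal. Work in a finite quotient of $G_\Omega$ through which $\bar U$, $\omega$ and $\rho$ factor. Its order is prime to $p$, so its ring $\mathcal W^+$ is a quotient of its real representation ring modulo 2. A maximal ideal is therefore given by evaluating characters at some $g\in C$, modulo a prime above 2.

If $g$ does not generate $C$, then the permutation character of the proper subgroup $\langle g\rangle P$ is odd at $g$. If $g$ generates $C$, then
$$x(g)=(\zeta+\zeta^{-1})^2(\zeta'+\zeta'^{-1}+2)$$
for non-trivial roots of unity $\zeta,\zeta'$ of odd order. This is a unit at 2. The claim follows.

The resulting relation descends to a number field $K'\subset\Omega$. We may assume that $M$ and $\bar U$ have images of order prime to $p$ over $K'$. To reach a contradiction, it suffices to prove that $\delta(M\otimes x\otimes O)=1$ for all $O\in\mathcal W^+(K')$.

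The orthogonal module $M\otimes\bar U(-1)$ lifts to an Artin representation $Y$. At every place $Y$ has the form $Z\oplus Z^\vee$, since $M$ is locally metabolic. By (G1), the class of $O$ lifts to an orthogonal Artin representation $\tilde O$. The abelian representation
$$V=U\otimes Y\otimes\tilde O\otimes(\rho\oplus\mathbf 1\oplus\eta)$$
is then hyperbolic at every place, in every realisation. Applying (5) at $p$ and at $\ell$ gives
$$\delta(M\otimes x\otimes O)=\delta(V)=\delta(V\bmod\ell).$$
Modulo $\ell$, the constituents of $\rho$ are $\mathbf 1$ and $\eta$. So every constituent of $V\bmod\ell$ has even multiplicity, and the last term is $1$ by Lemma 3.4. ∎

For an étale algebra $F$ of degree $n$, write $F^\natural=F^{\otimes2^n}$.

**Corollary 5.3.** *Let $M$ be locally metabolic over $K$, and let $F$ be an étale $K$-algebra of odd degree. Then $\delta(M)=\prod_{K'}\delta(M|_{K'})$, where $K'$ runs over the factors of $F^\natural$.*

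*Proof.* Let $\Pi$ be the permutation module of $F$. In the representation ring, $\Pi^{\otimes2}\equiv\psi^2\Pi\pmod2$, where $\psi^2$ is the Adams operation. So $\Pi^{\otimes2^n}\equiv n\equiv1\pmod 2$ on a Sylow 2-subgroup. Apply Theorem 5.2 to $M\otimes(\Pi^{\otimes2^n}\oplus\mathbf 1)$. ∎

## 6. Representations with pro-2 image

In this section all representations are 2-adic with pro-2 image. Hypothesis (Ш) is not used.

A *local pair* over a non-archimedean field $k$ is a symplectic $V$ with $H^0(k,V)=0$, together with a Lagrangian $F\subset H^1(k,V)$. In odd residue characteristic $F=0$.

A sequence $(V_m,F_m)$ *converges* to $(V,F)$ if there are self-dual lattices $T_m,T$ over a fixed coefficient ring with the following property. For each $N$ and all large $m$, there is a symplectic isomorphism $T_m/2^N\cong T/2^N$ that matches the subgroups of $H^1$ induced by $F_m$ and $F$.

**Theorem 6.1.** *For each $k$ there is a continuous function $\varepsilon$ from local pairs to $\bar{\mathbb Q}_2^\times$, with the following property.*

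*Let $V,V'$ be symplectic representations of $G_K$ of the same dimension, with local pairs $(V,F_v)$ and $(V',F'_v)$ at all finite places. Let $S$ be a finite set of finite places, containing those above 2, outside which $V$ and $V'$ are metabolic. Then*
$$(-1)^{\dim\operatorname{Sel}(V)+\dim\operatorname{Sel}(V')}\prod_{v\notin S}w(V,0)\,w(V',0)\equiv\prod_{v\in S}\frac{\varepsilon(V,F_v)}{\varepsilon(V',F'_v)}\pmod4 .$$

### 6.1. Units in group rings

Let $R$ denote the ring of integers of a finite unramified extension of $\mathbb Q_2(\sqrt5)$, enlarged when necessary. Let $\varphi$ be its Frobenius. Write $\chi=\chi_4\kappa^2$, where $\chi_4$ is the quadratic character of conductor 4 and $\kappa$ takes values in $1+2R$.

Let $H$ be a pro-2 Galois group through which $\chi$ factors. For $a\in R[[H]]^\times$ and a representation $X$, put $a(X)=\det(a\mid X\otimes\kappa^{-1})$. Then $a(X^*)=a^*(X)$, where $g^*=\chi_4(g)g^{-1}$.

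For a finite 2-group $G$, Oliver's logarithm is
$$\Gamma=(1-\tfrac12\Phi)\log:K_1(R[G])\to R[\text{conjugacy classes of }G],\qquad\Phi(r[g])=\varphi(r)[g^2].$$
We use the following facts [Ol, Thms. 6.6, 7.3, 8.7].

- The kernel of $\Gamma$ is generated by $G$, the roots of unity in $R$, and $SK_1(R[G])$.
- Its image is the kernel of the surjection $\sum r_g[g]\mapsto\prod(-g)^{\operatorname{Tr}r_g}$ onto $\{\pm1\}\times G^{ab}$.
- The group $SK_1(R[G])$ is a finite 2-group, and transfer along unramified extensions is an isomorphism on it.

Hence both $SK_1$ and the cokernel of $\Gamma$ are killed by enlarging $R$. In particular, suppose that $a(X)=1$ whenever $X\otimes\kappa^{-1}$ has finite image. Then $a(X)=1$ for all $X$, as one sees modulo each $2^N$.

Call $g$ *even* or *odd* according to the value of $\chi_4(g)$. Since $\Phi$ takes values in the even classes, we have $\Gamma(a^*)=\Gamma(a)^\dagger$, where
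$$(r[g])^\dagger=\begin{cases}r[g^{-1}]&g\text{ even},\\-r[g^{-1}]+\varphi(r)[g^{-2}]&g\text{ odd}.\end{cases}$$

Call $g$ *real* if it is conjugate to $g^{-1}$. Write $G_K(2)$ for the maximal pro-2 quotient of $G_K$.

**Lemma 6.2.** *For non-archimedean $k$, the only real element of $G_k(2)$ is $1$. For a number field $K$, every odd real element of $G_K(2)$ is a complex conjugation.*

*Proof.* The groups $G_k(2)$ and $G_{K(i)}(2)$ are torsion-free, and the non-trivial torsion elements of $G_K(2)$ are complex conjugations. So suppose that $hgh^{-1}=g^{-1}$ with $g$ of infinite order. In the global case we may take $h$ even, replacing it by $hg$. Then $h$ has infinite order, and $g,h^2$ generate a copy of $\mathbb Z_2^2$.

By Tate's theorem, $H^2(-,\mathbb Q_2/\mathbb Z_2)$ vanishes on all open subgroups, and hence on all closed subgroups. It does not vanish on $\mathbb Z_2^2$. ∎

**Lemma 6.3.** *Let $H=G_k(2)$, and let $t\in R[[H]]^\times$ satisfy $t^*=\pm t$ as functions of $X$. Then, as functions, $t=c\,g\,s\,s^*$ with $c\in R^\times$, $s\in R[[H]]^\times$ and $g\in\{\pm1\}\subset k^\times$.*

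*Proof.* The element $y=\Gamma(t)$ satisfies $y=y^\dagger$. In each finite quotient, its odd part is anti-invariant under inversion. So that part can be removed by subtracting some $z+z^\dagger$. What remains is even and invariant under inversion, and so has the form $z+z^\dagger$ plus a combination of real classes. By Lemma 6.2 and compactness, in the limit $y=z+z^\dagger+r[1]$.

The obstruction to $z\in\operatorname{im}\Gamma$ lies in $\{\pm1\}\times H^{ab}$, and $\dagger$ inverts its second component. After a quadratic extension of $R$, this obstruction is a square. We can therefore remove it by changing $z$ by some $w-w^\dagger$ and a multiple of $[1]$.

Writing $z=\Gamma(s)$ now gives $t=c\,g\,ss^*$ with $g\in H^{ab}$. The relation $t^*=\pm t$ forces $g^2=1$. ∎

**Lemma 6.4.** *Let $V,V'$ be symplectic representations of $G_K$ of the same dimension. The following holds for every sufficiently large finite set $\Sigma$ of finite places. Put $\mathcal G=G_{K,\Sigma\cup\infty}(2)$. If $a\in R[[\mathcal G]]^\times$ satisfies $aa^*=cg$ as functions, with $c\in R^\times$ and $g\in\mathcal G$, then $a(V)\equiv a(V')\pmod4$.*

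*Proof.* Choose self-dual lattices $T,T'$. Let $G$ be a finite quotient of $G_K(2)$ through which $\chi_4$ factors, as well as the actions on $T\otimes\kappa^{-1}$ and $T'\otimes\kappa^{-1}$ modulo 4. By Lemma 6.2 and compactness, there is a finite quotient $G'\to G$ whose odd real elements all map to complex conjugations. Let $\Sigma$ contain the places ramified in $G'$, $V$ or $V'$.

Over $G'$, the element $x=\Gamma(a)$ satisfies $x+x^\dagger\in R[1]$. So its odd part is invariant under inversion. After subtracting some $w-w^\dagger$, that part is supported on real classes.

Now pass to $G$ and subtract multiples of classes of complex conjugations. The remainder is even. It therefore has the form $w-w^\dagger+r[1]$. Hence, after enlarging $R$, we have in $K_1(R[G])$
$$a=c'\,g'\,(b/b^*)\prod_\iota a_\iota .$$
Here $c'\in R^\times$, $g'\in G$, and $a_\iota\in R[\langle\iota\rangle]^\times$ for complex conjugations $\iota$.

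Evaluate this on $T/4$ and $T'/4$. The factor $b/b^*$ gives $1$ by self-duality. The values of the other factors depend only on the dimension. ∎

### 6.2. Determinants of cohomology

We use the determinant functor of [KM]. Below, $\doteq$ means equality up to a factor $c^{\,n}$, where $2n$ is the dimension of the symplectic representation and $c$ does not depend on the representation. This absorbs the sign conventions, which depend only on Euler characteristics.

Let $\Sigma$ contain the places above 2. Put $\mathcal G=G_{K,\Sigma\cup\infty}(2)$ and $\Lambda=\mathbb Z_2[[\mathcal G]]$. Define $R\Gamma_c$ using ordinary cohomology at all places of $\Sigma\cup\infty$. By [FK, §1.6] there are bounded complexes of finite free modules with
$$R\Gamma_c(X)=P\otimes X,\qquad R\Gamma_c(X^*)^\vee[-3]=P^\dagger\otimes X,\qquad R\Gamma(K_v,X)=P_v\otimes X\quad(v\in\Sigma).$$
Here $P$ has Euler characteristic 0, and $P^\dagger$ is its twisted dual. The complex $P_v$ is defined over $\mathbb Z_2[[G_{K_v}(2)]]$. Fix a basis of $P$, the dual basis of $P^\dagger$, and a basis of each $P_v$ that depends only on $K_v$.

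**The global unit.** Poitou–Tate duality, with Tate cohomology at real places [Ne1, §5.7], gives a map $\alpha:P\to P^\dagger$. Its cone is an extension of a perfect complex $P_\infty$ by $\bigoplus_{v\in\Sigma}P_v$. The cohomology of $P_\infty$ is $\bigoplus_{v\mid\infty}\Lambda^{G_v}$ in degree 0 and $\bigoplus_{v\mid\infty}\Lambda(-1)^{G_v}$ in degree 2.

We check that $P_\infty$ is a sum of complexes induced from the decomposition groups $G_v$. It is determined by a class in $\operatorname{Ext}^3_\Lambda(H^2,H^0)$. By Shapiro's lemma, this group is a sum over pairs of real places $v,w$. The $(v,w)$ term has one copy of $\mathbb F_2$ for each fixed point of $G_v$ on $\mathcal G/G_w$.

These fixed points are the real places of the fixed field of $G_v$. There is only one, because $H^3(G_v,\mathbb F_2)=\mathbb F_2$ detects all of them [NSW, §10.6]. So the class is a sum of classes induced from the $G_v$. At real places they are non-zero, since $P_\infty$ is perfect. They therefore define perfect complexes over $\mathbb Z_2[G_v]$, for which we also fix bases.

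Comparing all these bases under $\alpha$ gives an element of $K_1(\Lambda)$. As $\Lambda$ is local, it defines a function $u(X)$ with $u\in R[[\mathcal G]]^\times$.

**The local factors.** Let $V$ be symplectic, with a symplectic basis. Let $U_v\to R\Gamma(K_v,V)$ be a self-dual local condition. We use two kinds: $F[-1]$ for a local pair, and $R\Gamma(K_v,C)$ for a stable Lagrangian $C$. The triangle
$$U_v\to R\Gamma(K_v,V)\to U_v^\vee[-2]$$
trivialises $\det R\Gamma(K_v,V)$. Let $f_v(V,U_v)$ be the ratio of this trivialisation to the fixed basis.

For $U_v=R\Gamma(K_v,C)$, this ratio is computed from the duality isomorphism $P_v\otimes C^*\to(P_v\otimes C)^\vee[-2]$. That isomorphism is defined over the group ring, so
$$f_v(V,R\Gamma(K_v,C))\doteq t_v(C)^{-1}\quad\text{for some }t_v\in R[[G_{K_v}(2)]]^\times. \tag{6}$$
Graded commutativity of cup product gives $t_v^*=\pm t_v$.

**Lemma 6.5.** *Suppose that $H^0(K,V)=0$, and let $\mathcal C$ be the Selmer complex defined by the $U_v$. Then*
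$$(-1)^{h^1(\mathcal C)}\doteq u(V)\prod_{v\in\Sigma}f_v(V,U_v).$$

*Proof.* There is a skew-symmetric duality $\beta:\mathcal C\cong\mathcal C^\vee[-3]$ [Ne1, Ch. 6]. The map $\alpha$ factors as
$$R\Gamma_c(V)\to\mathcal C\xrightarrow{\ \beta\ }\mathcal C^\vee[-3]\to R\Gamma_c(V)^\vee[-3].$$
The outer maps have cones $\bigoplus U_v$ and $\bigoplus U_v^\vee[-2]$, with $U_v=V^{G_v}$ at infinite places. These cones assemble into the cone of $\alpha$ through the local triangles. All of them are cones of maps of cochain complexes, so determinants multiply. The archimedean factors are powers of a constant.

The right-hand side is therefore the determinant of $\beta$, taken via $\det\mathcal C^\vee[-3]=\det\mathcal C$.

Consider a complex $d:Q^1\to Q^2$ with a duality $(a,b)$, written so that $bd=d^ta$. Its determinant is $\det a/\det b$; this normalisation is forced, since acyclic complexes must give $1$. We compute on the cohomology of $\mathcal C$, which lies in degrees 1 and 2. There $d=0$, and skew-symmetry says that $b=-a^t$. So the determinant is $(-1)^{h^1(\mathcal C)}$. ∎

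### 6.3. Proof of Theorem 6.1

Write $t_v=c_vg_vs_vs_v^*$ as in Lemma 6.3, with choices depending only on $K_v$. Put $\varepsilon(V,U_v)=s_v(V)f_v(V,U_v)$.

This function is continuous on local pairs. For $s_v$ that is clear. The factor $f_v$ is a rational function of the differentials of $P_v\otimes V$, the duality map and the space of cocycles lifting $F$. These data converge, and the ranks of the differentials are constant because $H^0=H^2=0$.

By (6),
$$\varepsilon(V,R\Gamma(K_v,C))\doteq(\det C)(g_v). \tag{7}$$

Apply Lemma 6.5 to $X\oplus X^*$, with $U_v=R\Gamma(K_v,X)$ and $X\otimes\kappa^{-1}$ of finite image. Here $h^1(\mathcal C)=h^1(X)+h^2(X)$. The global Euler characteristic formula gives
$$(-1)^{h^1(\mathcal C)}\doteq\prod_{v\text{ real}}(\det X)_v(-1). \tag{8}$$
It follows that $a=u/\prod s_v$ satisfies the hypothesis of Lemma 6.4. So for two representations $V,V'$ of the same dimension and $\Sigma$ large, Lemma 6.5 gives
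$$(-1)^{h^1(\mathcal C)+h^1(\mathcal C')}\equiv\prod_{v\in\Sigma}\frac{\varepsilon(V,U_v)}{\varepsilon(V',U'_v)}\pmod 4. \tag{9}$$

Next we show that $g_v=-1$. This is a local statement, so we may take $K$ to have a real place. By class field theory, there is a character $\theta$ of 2-power order with $\theta_w(-1)=-1$ exactly at $v$ and at one real place. Apply (9) to $X\oplus X^*$ for $X=\theta\kappa$ and for $X=\kappa$. By (7) and (8), $\theta_v(g_v)=-1$, as required.

Finally, apply (9) to the representations in the theorem. Use $F_v$ and $F'_v$ at places of $S$, and stable Lagrangians $C_v$ and $C'_v$ at places of $\Sigma\setminus S$. Then
$$h^1(\mathcal C)=\dim\operatorname{Sel}(V)+\sum_{v\in\Sigma\setminus S}h^1(K_v,C_v).$$
At the places of $\Sigma\setminus S$ we have $w(V,0)=(\det C_v)(-1)(-1)^{h^1(K_v,C_v)}$. The same holds for $V'$, and the theorem follows from (7). ∎

## 7. Locally metabolic modules

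### 7.1. Comparison with totally real fields

**Proposition 7.1.** *Let $M=\bigoplus_i\operatorname{Ind}_{K_i/K}N_i$ be 2-primary and locally metabolic, with each $N_i$ symplectic of dimension 2. At each $p$-adic place $v$ of each $K_i$, choose a dihedral lift $V_{i,v}$ of $N_{i,v}$. This choice may be omitted when $N_{i,v}$ is reducible. Then*
$$\delta(M)=D\Big(\bigoplus_{i,v}\operatorname{Ind}_{K_{i,v}/\mathbb Q_p}V_{i,v}\Big).$$

*Proof.* **Step 1: a second module with the same local behaviour.** Put $M_1=\operatorname{Ind}_{K/\mathbb Q}M$. Let $S$ consist of $2$, $p$ and the primes ramified in $M_1$. Fix $q\notin S$ as in §4.1.

Choose totally real fields $K'_i$ in which $q$ splits completely, with $K'_i\otimes\mathbb Q_v\cong K_i\otimes\mathbb Q_v$ for $v\in S$. Proposition 4.2 gives $U_i/K'_i$ whose reduction $N'_i$ is 2-primary and is isomorphic to $N_i$ at all places above $S$. Above $p$ we prescribe the chosen $V_{i,v}$. At the other places where $N_i$ is irreducible we prescribe its canonical lift. At the remaining places above $S$ we prescribe characters.

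Suppose that $V_q$ occurs an odd number of times in total. Then add to $M_1$ the summand $\nu\oplus\nu^*$ over $\mathbb Q$, and treat it in the same way. This does not change $\delta(M_1)$, and it adds one more copy of $V_q$.

Put $U=\bigoplus\operatorname{Ind}_{K'_i/\mathbb Q}U_i$ and $M'_1=\bar U$. Then $U$ is metabolic at every prime other than $p$. At primes of $S$, this holds because the canonical lift of $M$ is metabolic. At $p$, the representation $U$ is the sum of the one in the statement and a hyperbolic one.

So $M'_1$ is locally metabolic. As $\delta(U)=1$, formula (5) shows that $\delta(M'_1)$ is the right-hand side of the proposition. It remains to prove that $\delta(M_1)=\delta(M'_1)$.

**Step 2: abelian varieties.** Take $E$ as in Proposition 4.4, large enough that the $N_i$, the $N'_i$ and symplectic isomorphisms between their localisations are defined over $\mathfrak f$. Above $S$, these isomorphisms identify the spaces of sections of $\mathcal E_{N_i}$ and $\mathcal E_{N'_i}$.

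Fix general local sections above $S$. Choose sequences of global sections, over $K_i$ and over $K'_i$, that converge to them. We suppress the index of the sequence.

The zero schemes $Z_i$ and $Z'_i$ have odd degree. So $\prod_i\operatorname{Res}_{K_i/\mathbb Q}Z_i=\operatorname{Spec}F$ has odd degree. Over $K_i\otimes F$ we obtain $B_i$ with $B_i[\mathfrak p]=N_i$. Put
$$V=\bigoplus_i\operatorname{Ind}_{K_i\otimes F^\natural/\mathbb Q}V(B_i),$$
and define $V'$ in the same way from the $Z'_i$. By Corollary 5.3, $\delta(\bar V)=\delta(M_1)$ and $\delta(\bar V')=\delta(M'_1)$.

We claim that $V$ and $V'$ are metabolic outside $S$. Suppose that some $V(B_i)$ or $V(B'_i)$ is irreducible at a place not above $p$. Then its twist by $\chi^{-1/2}$ has finite image. Reduction is injective on this image, since $\mathfrak p$ is odd and unramified. So the reduction is irreducible, and the representation is its canonical lift. Outside $S$ this can happen only for $V'$ at $q$, where such summands occur in pairs. This proves the claim.

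**Step 3: passing to the prime 2.** The prime of $E$ above 2 has residue field $\mathbb F_2$. Hence there is a field $F_1$ of odd degree over which the 2-adic realisations of $V$ and $V'$ have pro-2 image. Its degree is bounded along the sequence. By Corollary 5.3, it suffices to show that $\delta(\bar V|_{K'})\,\delta(\bar V'|_{K'})=1$ for each factor $K'$ of $F_1^\natural$.

Only finitely many local fields can occur as completions of these $K'$ above $S$. Over each of them, $V$ and $V'$ come from abelian varieties that converge to the same limit. Torsion subgroups of any fixed order, and their Kummer images, are locally constant in families. So, far enough along the sequence:

- $(\bar V,L_V)\cong(\bar V',L_{V'})$ at all places above $S$;
- the ratios of the values of $\varepsilon$ in Theorem 6.1 are $\equiv1\pmod4$.

By the first point, (4) and Lemmas 3.2 and 3.3, the required product is
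$$(-1)^{r(V/K')+r(V'/K')}\prod_{v\nmid S}w(V/K'_v)\,w(V'/K'_v).$$
Now read this expression in the 2-adic realisations, using (Ш) and Lemma 3.2. By Theorem 6.1 and the second point, it is $\equiv1\pmod4$. So it equals $1$. ∎

**Corollary 7.2.** *Let $V,V'$ be dihedral representations of a $p$-adic field, with 2-primary reductions. If $\bar V\cong\bar V'$, then $D(V\oplus V')=1$. If $\bar V$ is reducible, then $D(V)=1$.*

*Proof.* Proposition 4.2 gives a 2-primary global module $N$ that equals $\bar V$ at one $p$-adic place and is reducible at the others. Apply Proposition 7.1 to the metabolic module $N\oplus N$, which has $\delta=1$. Choose the lift $V$ for the first copy. For the second copy, choose $V'$ or omit the lift. ∎

### 7.2. The general locally metabolic module

**Theorem 7.3.** *Every locally metabolic module has $\delta(M)=1$.*

*Proof.* By Corollary 5.3 we may assume that $M$ is 2-primary. Over a finite field of order $\equiv1\pmod4$, the monomial subgroup of $\mathrm{GSp}_{2n}$ has odd index. So $M=\bigoplus\operatorname{Ind}_{K_i/K}N_i$ as in Proposition 7.1. It suffices to choose the lifts so that the total defect is $1$ over each $p$-adic completion $k$ of $K$.

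Let $N$ be an irreducible localisation of some $N_i$, over a field $k'\supset k$ with residue field of order $Q'$. Inertia acts on $N$ by distinct characters $\theta$ and $\theta^{Q'}$, with $\theta^{Q'+1}=\omega$. The character $\theta^{Q'-1}$ has 2-power order.

If $Q'$ were a square, the 2-part of the order of $\theta$ would divide $2(p-1)$, and hence $Q'-1$. This would give $\theta^{Q'}=\theta$. So $k'$ has odd residue degree, and $N=\operatorname{Ind}\theta$ is induced from $k'\mathbb Q_{p^2}$.

Fix a character inducing a dihedral representation from $\mathbb Q_{p^2}$ to $\mathbb Q_p$. Divide it by the Teichmüller lift of its reduction, and call the result $\xi$. Lift each such $N$ to $\operatorname{Ind}(\tilde\theta\xi)$, where the tilde denotes the lift with the same prime-to-$p$ image. Omit the reducible localisations.

The sum of the inductions of these lifts to $k$ is
$$V=\operatorname{Ind}_{l/k}(\tilde X\otimes\xi),\qquad l=k\mathbb Q_{p^2}.$$
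Here $X$ is tame and satisfies $X^\tau\cong X^*$, where $\tau$ generates $\operatorname{Gal}(l/k)$.

The irreducible constituents $Y$ of $X$ with $Y^\tau\not\cong Y^*$ pair off, and contribute hyperbolic summands to $V$. Suppose instead that $Y^\tau\cong Y^*$. Let $Q$ be the order of the residue field of $k$. An inertial character $\theta$ of $Y$ then satisfies $\omega\theta^{-1}=\theta^{Q^m}$ with $m$ odd. So $\theta^{Q^{2m}}=\theta$, and $\dim Y$ divides $m$. As $\dim Y$ is a power of 2, $Y$ is a character.

Thus $\operatorname{Ind}(\tilde Y\xi)$ is irreducible and self-dual of dimension 2. Either it is dihedral, or its pairing is symmetric and it occurs with even multiplicity.

It follows that $V$ is the sum of a hyperbolic representation and dihedral representations of $G_k$ with 2-primary reductions. Since $\bar V$ is metabolic, the irreducible reductions occur in pairs. So $D(V)=1$ by Corollary 7.2. ∎

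## 8. Global results

**Lemma 8.1.** *The sign (2) does not depend on $V$ or on its lattice. It is unchanged if an elementary representation is added to $V$.*

*Proof.* Let $V$ be standard with $\bar V$ metabolic. Induce it to $\mathbb Q_v$, and globalise it to $U$ by Corollary 4.3. Then $\bar U$ is locally metabolic. So (5) and Theorem 7.3 give $D(V)=1$.

By Lemma 3.1(4), the product of the values of (2) for two choices $V,V'$ is $D(V\oplus V')$. This is $1$ by the previous paragraph, since elementary summands have defect $1$. ∎

**Theorem 8.2** (= Theorem 1.4). *For every symplectic module $M$ over a number field, $\sigma(M,L)=\prod_vw(M,L_v)$.*

*Proof.* By Lemma 3.1(5), both sides are invariant under induction. So we may take $K=\mathbb Q$. By Lemma 4.1 and Corollary 4.3, there is $U$ with $\delta(U)=1$ such that $M\oplus\bar U$ is locally metabolic. Theorem 7.3, (4) and Lemma 8.1 give
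$$1=\delta(M\oplus\bar U)=\sigma(M,L)\,(-1)^{r(U)}\prod_vw(U/\mathbb Q_v)\,w(M,L_v).$$
The terms involving $U$ multiply to $\delta(U)=1$. ∎

**Theorem 8.3.** *Under (Ш), the parity conjecture holds for all abelian varieties over number fields.*

*Proof.* By Weil restriction we may take $K=\mathbb Q$. Let $p\ge5$ be a prime of good reduction that is coprime to the degree of some polarisation. By (4) and Theorem 8.2, it suffices to show that $w(A[p],L_v)=w(A/\mathbb Q_v)$ for all $v$, where $L_v$ is the Kummer image.

For finite $v\ne p$, choose $V$ with $V_pA\oplus V$ metabolic (Lemma 4.1), and apply Lemmas 3.2 and 3.3. At the real place, both signs are $(-1)^{\dim A}$.

Let $v=p$. By Raynaud's theorem, inertia acts on an irreducible symplectic constituent of $A[p]\otimes\bar{\mathbb F}_p$ through the conjugates of $\prod_{i=1}^{2f}\omega_i^{a_i}$. Here the $\omega_i$ are the fundamental characters and $a_i\in\{0,1\}$. Self-duality gives $a_i+a_{i+f}=1$. So in Lemma 4.1 we can take $V$ crystalline, using the corresponding Lubin–Tate characters. Both $V$ and $A$ then have root number $1$.

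The local condition on $A[p]\oplus\bar V$ is the Fontaine–Laffaille condition [BK, §4], and so is its preimage for a stable Lagrangian $C$. Let $a$ be the number of Fontaine–Laffaille weights of $C$ equal to 1. Then $\dim L_C-h^0(C)=a$, and $\det C=\omega^a$ on inertia. So (1) equals $(-1)^a(-1)^a=1$. ∎

**Theorem 8.4** (= Theorem 1.2). *Under (Ш), $(-1)^{\operatorname{rk}A/K}\,|Ш_{A/K}|\,z_K(\lambda)=\prod_vW(A/K_v,\lambda)$ up to rational squares and powers of 2.*

*Proof.* The signs agree by Theorem 8.3. Let $p$ be odd, and take $\phi$, $A'$, $\lambda'$ and $N$ as in Definition 1.5.

The pairing $\langle x,\lambda'y\rangle$ on $Ш_{A'/K}[p^\infty]$ is alternating, and its kernel is the $\lambda'$-torsion [Fl, PS]. Hence $\operatorname{ord}_p|Ш_{A'/K}|\equiv\operatorname{ord}_p|Ш_{A'/K}[\lambda']|\pmod 2$. The descent sequence for $\lambda'$ and Theorem 8.2 then give
$$(-1)^{\operatorname{ord}_p\left(|Ш_{A'/K}|\,z_K(\lambda')\right)}=\sigma(N,L)=\prod_vw(N,L_v).$$

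Finally, $z_K(\lambda)=z_K(\phi)\,z_K(\lambda')\,z_K(\phi^t)$. The Cassels–Tate formula [Mi, §I.7] says that
$$\frac{|Ш_{A/K}|}{|Ш_{A'/K}|}\cdot\frac{z_K(\phi)}{z_K(\phi^t)}=\prod_vz_{K_v}(\phi).$$
Therefore $(-1)^{\operatorname{ord}_p(|Ш_{A/K}|\,z_K(\lambda))}=\prod_vw_p(A/K_v,\lambda)$, as required. ∎

## References

[BDJ] K. Buzzard, F. Diamond, F. Jarvis, *On Serre's conjecture for mod ℓ Galois representations over totally real fields*, Duke Math. J. 155 (2010).

[BK] S. Bloch, K. Kato, *L-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I, 1990.

[BKNO] A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, *A local sign decomposition for symplectic self-dual Galois representations of rank two*, arXiv:2508.17776.

[CFKS] J. Coates, T. Fukaya, K. Kato, R. Sujatha, *Root numbers, Selmer groups, and non-commutative Iwasawa theory*, J. Algebraic Geom. 19 (2010).

[DD] T. Dokchitser, V. Dokchitser, *Root numbers and parity of ranks of elliptic curves*, J. reine angew. Math. 658 (2011).

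[DGKM] V. Dokchitser, H. Green, A. Konstantinou, A. Morgan, *Parity of ranks of Jacobians of curves*, arXiv:2211.06357.

[DM] V. Dokchitser, C. Maistret, *On the parity conjecture for abelian surfaces*, arXiv:1911.04626.

[FK] T. Fukaya, K. Kato, *A formulation of conjectures on p-adic zeta functions in noncommutative Iwasawa theory*, Proc. St. Petersburg Math. Soc. XII, 2006.

[Fl] M. Flach, *A generalisation of the Cassels–Tate pairing*, J. reine angew. Math. 412 (1990).

[Ge] T. Gehrunger, *The Parity Conjecture for semistable genus-2 Jacobians*, arXiv:2612.48326.

[Ke] S. Keil, *Examples of non-simple abelian surfaces over the rationals with non-square order Tate–Shafarevich group*, arXiv:1206.1822.

[KM] F. Knudsen, D. Mumford, *The projectivity of the moduli space of stable curves I*, Math. Scand. 39 (1976).

[Ko] A. Konstantinou, *A note on the order of the Tate–Shafarevich group modulo squares*, arXiv:2404.16785.

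[Ma] J. Martinet, *Character theory and Artin L-functions*, in Algebraic Number Fields (Durham), 1977.

[Mi] J. Milne, *Arithmetic Duality Theorems*, 2nd ed., 2006.

[MR] B. Mazur, K. Rubin, *Finding large Selmer rank via an arithmetic theory of local constants*, Ann. of Math. 166 (2007).

[MS] A. Morgan, A. Smith, *The Cassels–Tate pairing for finite Galois modules*, arXiv:2103.08530.

[Ne1] J. Nekovář, *Selmer complexes*, Astérisque 310 (2006).

[Ne2] J. Nekovář, *Some consequences of a formula of Mazur and Rubin for arithmetic local constants*, Algebra Number Theory 7 (2013).

[Ne3] J. Nekovář, *Compatibility of arithmetic and algebraic local constants (the case ℓ ≠ p)*, Compos. Math. 151 (2015).

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., 2008.

[Ol] R. Oliver, *Whitehead Groups of Finite Groups*, LMS Lecture Note Series 132, 1988.

[PS] B. Poonen, M. Stoll, *The Cassels–Tate pairing on polarized abelian varieties*, Ann. of Math. 150 (1999).

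[Qu] D. Quillen, *The Adams conjecture*, Topology 10 (1971).

[Ra] M. Rapoport, *Compactifications de l'espace de modules de Hilbert–Blumenthal*, Compos. Math. 36 (1978).

[Sc] C. Scheiderer, *Sums of squares of regular functions on real algebraic varieties*, Trans. Amer. Math. Soc. 352 (2000).

[Se] J.-P. Serre, *Linear Representations of Finite Groups*, 1977.

[St] W. Stein, *Shafarevich–Tate groups of nonsquare order*, in Modular Curves and Abelian Varieties, 2004.

[SW] W. Sawin, M. M. Wood, *Finite quotients of 3-manifold groups*, Invent. Math. 237 (2024).

[Ta1] R. Taylor, *On Galois representations associated to Hilbert modular forms*, Invent. Math. 98 (1989).

[Ta2] R. Taylor, *Remarks on a conjecture of Fontaine and Mazur*, J. Inst. Math. Jussieu 1 (2002).
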